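\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}{Remark}
\numberwithin{equation}{section}

\newcommand{\fM}{\mathfrak M}
\newcommand{\oM}{\overline{\mathfrak M}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\ch}{{\rm ch}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\oMt}{\omega_{\mathfrak M,t}}

\title[Instanton moduli spaces on collapsed K3 surfaces]{Adiabatic limits of instanton moduli spaces on collapsed K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit of the moduli space of anti-self-dual $SU(n)$ connections on an elliptic $K3$ surface, with its hyperk\"ahler $L^2$ metric, when the Ricci-flat metric of the surface collapses the fibers. The surface is projective and has a section, while the rank, the charge and the singular fibers are arbitrary. We show that the whole moduli space converges in the measured Gromov-Hausdorff sense to a complex projective space, namely the space of special Lagrangian cycles of the mirror with the McLean metric. The convergence is realized by the map taking a connection to its spectral cover. It is uniform over all connections, including those which are about to bubble and those whose spectral cover is not reduced. Over the smooth spectral covers the metric is semi-flat up to an exponentially small error. We also identify the $L^2$ metric with the singular Calabi-Yau metric of the Donaldson-Uhlenbeck compactification. This answers a question of Datar, Jacob and Zhang.
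\end{abstract}

\maketitle

\section{Introduction}

Adiabatic limits connect gauge theory in dimension four with holomorphic curves. If a $4$-manifold is fibered by Riemann surfaces whose area tends to zero, anti-self-dual connections are expected to turn into holomorphic families of flat connections on the fibers. Dostoglou and Salamon \cite{DS} made this precise in their proof of the Atiyah-Floer conjecture for mapping tori. In physics the same limit reduces Yang-Mills theory to a sigma model \cite{BJSV}. That prediction concerns the moduli space as a whole, together with its $L^2$ metric. For a fixed $4$-manifold, the geometry of this metric was studied by Groisser-Parker \cite{GP} and Feehan \cite{Fe}.

Mirror symmetry gives a second reason to study the limit. The conjecture of Strominger, Yau and Zaslow \cite{SYZ}, in the metric form of Gross-Wilson \cite{GW} and Kontsevich-Soibelman \cite{KS}, describes a Calabi-Yau manifold near a large complex structure limit as a collapsing torus fibration. Its extension to bundles \cite{Va,LYZ} matches the moduli space of Hermitian-Yang-Mills connections with a moduli space of special Lagrangian cycles in the mirror, equipped with flat $U(1)$-connections. The second space also has a natural metric, due to McLean \cite{McL} and Hitchin \cite{Hi}. Fukaya \cite{Fuk} conjectured that individual connections converge to Lagrangian cycles in the adiabatic limit. The present paper compares the two moduli spaces themselves, as metric spaces, for elliptic K3 surfaces.

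Let $f:M\to N\cong\mathbb{CP}^1$ be a projective elliptic K3 surface with a section $\sigma$ and fiber class $l$. For an ample class $\alpha$, let $\omega_t$ be the Ricci-flat K\"ahler metric in the class $l+t\alpha$. As $t\to0$ the surface collapses to $N$ \cite{GW,To,GTZ}. Building on \cite{DJ}, Datar, Jacob and Zhang \cite{DJZ} studied sequences of anti-self-dual $SU(n)$-connections along this family. They assumed that the singular fibers have type $I_1$ or $II$, and that the spectral covers have a limit whose horizontal part is reduced. They proved that a subsequence converges, away from finitely many fibers, to the Fourier-Mukai transform of a special Lagrangian multi-section of the mirror. In the closing remark of \cite[Section 3]{DJZ}, motivated by the duality between F-theory and the heterotic string \cite{FMW0}, they ask how the hyperk\"ahler structure of the moduli space $\fM_t$ of such connections degenerates.

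Our main result, Theorem \ref{thm-main}, answers this question for every non-empty moduli space and with no condition on the singular fibers. Let $c$ be the second Chern number. Taking spectral covers defines a map $p$ from $\fM_t$ to the linear system $B=|n\sigma+cl|$, which is a projective space of dimension $g=n(c-n)+1$. The points of $B$ are special Lagrangian cycles of the mirror. We show that the McLean metric defines a distance $d_B$ on all of $B$, and that the $L^2$ distance $d_t$ satisfies
$$\lim_{t\to0}\ \sup_{x,y\in\fM_t}\big|d_t(x,y)-d_B(p(x),p(y))\big|=0 .$$
Thus the $4g$-dimensional manifold $\fM_t$ collapses to $\mathbb{CP}^g$, and the limit metric has an explicit K\"ahler potential. Theorem \ref{thm-main2} shows that over the smooth spectral covers the $L^2$ metric differs from a semi-flat metric by $O(e^{-\delta/\sqrt t})$.

Two groups of earlier results are closest to ours. For compact hyperk\"ahler manifolds with a Lagrangian fibration, Gromov-Hausdorff collapse to the base was proved by Gross-Wilson \cite{GW} in dimension two and by Tosatti-Zhang \cite{TZ} in general; see also Song-Tian-Zhang \cite{STZ}. For moduli spaces of Higgs bundles, the $L^2$ metric was compared with a semi-flat metric over the smooth spectral curves in \cite{MSWW,DN,Fr,Mo}. Neither group applies here. The manifold $\fM_t$ is incomplete, and its natural compactification is singular. If $\gcd(n,c)>1$ and $(n,c)\neq(2,4)$, even the Gieseker compactification has no symplectic resolution \cite{KLS}. So we do not have complete Ricci-flat approximations to which the comparison geometry of \cite{TZ,STZ} could be applied. The main difficulty is to control the connections over the discriminant of $B$, where bubbling and non-reduced spectral covers occur. One has to show that this region contains neither long thin ends nor short cuts.

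We do not analyze these connections one at a time. We first prove that the $L^2$ metric is the singular Calabi-Yau metric, in the sense of \cite{EGZ}, of the Donaldson-Uhlenbeck compactification (Theorem \ref{thm-main3}). The point is an exact computation of its volume, which shows that no Monge-Amp\`ere mass is lost at the boundary. The estimates of \cite{DGG,GPSS,CCH} then give a Sobolev inequality and a Schwarz lemma which are uniform in $t$, and this rules out thin ends. To rule out short cuts, we construct holomorphic flux functions near an arbitrary divisor in $B$, possibly reducible or non-reduced. Their gradients have subharmonic norm on $\fM_t$, so sharp bounds over the smooth spectral covers propagate across the discriminant. These functions are numerous enough to measure the McLean length of every path in $B$.

The paper is organized as follows. Section 2 reviews the moduli space and its compactifications, constructs the spectral map, and recalls the results on Monge-Amp\`ere equations that we use. Section 3 states the main theorems and their meaning for mirror symmetry. In Section 4 we prove Theorem \ref{thm-main}, assuming the other two theorems and four propositions. Section 5 proves Theorem \ref{thm-main3}, and Section 6 derives the uniform estimates from it. Section 7 proves Theorem \ref{thm-main2}. Section 8 studies the McLean metric along the discriminant. The appendix contains a dimension count.

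\section{Preliminaries}

Throughout, $f:M\to N\cong\mathbb{CP}^1$ is a projective elliptic K3 surface with a section, whose image is denoted by $\sigma$. We write $M_w=f^{-1}(w)$, and $l$ for the class of a fiber. Fix an ample class $\alpha\in NS(M)_{\mathbb Q}$, normalized by $\alpha\cdot l=1$, and let $\omega_t$ be the Ricci-flat K\"ahler metric in $\alpha_t=l+t\alpha$. Its volume is
$$\kappa_t=\tfrac12\alpha_t^2=t+\tfrac12t^2\alpha^2 .$$
Let $\Omega$ be a holomorphic $2$-form with $\int_M\Omega\wedge\overline\Omega=4$. Then $(\omega_t,\sqrt{\kappa_t}\,\Omega)$ is a hyperk\"ahler structure, by which we mean that the K\"ahler form and the real and imaginary parts of the holomorphic form are a hyperk\"ahler triple.

We fix integers $n\geq2$ and $c\geq2n$, and put $g=n(c-n)+1$. Constants denoted by $C$ may change from line to line, but never depend on $t$. Complex structures are denoted by $I$, and $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$.

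\subsection{Anti-self-dual connections}
We refer to \cite{DK,Kob} for the following facts. Let $\fM_t$ be the space of gauge equivalence classes of irreducible $\omega_t$-anti-self-dual connections on the $SU(n)$-bundle with $c_2=c$. By the Donaldson-Uhlenbeck-Yau theorem it is the moduli space of $\alpha_t$-slope stable bundles of rank $n$ with $c_1=0$ and $c_2=c$. It is a complex manifold of dimension $2g$. Tangent vectors are harmonic $\mathfrak{su}(n)$-valued $1$-forms $a$, and the $L^2$ metric is
$$|a|^2=-\frac1{4\pi^2}\int_M\tr(a\wedge\star a).$$
It is the metric of the hyperk\"ahler structure $(\oMt,\sqrt{\kappa_t}\,\Omega_\fM)$, where
$$\oMt(a,b)=-\frac1{4\pi^2}\int_M\tr(a\wedge b)\wedge\omega_t,\qquad \Omega_\fM(a,b)=-\frac1{4\pi^2}\int_M\tr(a\wedge b)\wedge\Omega .$$
The second form is that of Mukai \cite{Mu}, and depends only on the holomorphic structures.

Locally on $\fM_t$ there is a universal bundle $\mathbb V$, unique up to a line bundle pulled back from $\fM_t$. Hence $\mathbb A={\rm End}\,\mathbb V$ is defined on all of $\fM_t\times M$, and the Hermitian-Einstein metrics give it a Hermitian metric. Expanding the Chern-Weil forms gives the fiber integral formulas (cf. \cite[Section 6.5]{DK} and \cite{ST})
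\begin{equation}\label{fiberint}
\oMt=-\frac1{2n}\int_M\ch_2(\mathbb A)\wedge\omega_t,\qquad \Omega_\fM=-\int_M\ch_2(\mathbb V)\wedge\Omega .
\end{equation}
For reasons of type, the last integral depends only on the Dolbeault class of $\ch_2(\mathbb V)$.

We will use one fact from linear algebra.

\begin{lem}\label{linear}
Let $(\omega,\Omega')$ be a hyperk\"ahler structure, $\mathcal V$ a complex Lagrangian subspace of a tangent space, and $\mathcal H$ its orthogonal complement. Then $\mathcal H$ is Lagrangian, and $\re\Omega'$ identifies it isometrically with the dual of $\mathcal V$. Conversely, a K\"ahler form which admits such a splitting at every point forms a hyperk\"ahler structure with $\Omega'$.
\end{lem}

\begin{proof}
If $J$ is the complex structure with K\"ahler form $\re\Omega'$, then $\mathcal H=J\mathcal V$, which gives the first claim. For the converse, a unitary basis of $\mathcal V$ and its dual basis put both forms in the standard shape, and a pointwise hyperk\"ahler triple of closed forms is hyperk\"ahler.
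\end{proof}

\subsection{Compactifications of the moduli space}\label{compact}
Consider torsion-free sheaves with Mukai vector $v=(n,0,n-c)$. Along a segment of ample classes, their slope stability and slope semi-stability can change only where the segment crosses a wall $\xi^\perp$, with $\xi\in NS(M)$ and $-n^3c/2\leq\xi^2<0$ \cite[Section 4.C]{HL}. Suppose $\xi\cdot\alpha_t=0$. The projection of $l$ to the negative definite space $\alpha_t^\perp$ has square $-t^2/\alpha_t^2\geq-t/2$, so $(\xi\cdot l)^2\leq n^3ct/4$. Fix a rational number $t_0>0$ with $n^3ct_0<2$. Then any wall meeting $\{\alpha_t:0<t\leq2t_0\}$ contains this whole segment, so neither notion depends on $t\in(0,2t_0]$.

From now on $t\leq t_0$, and we write $\fM$ for the common complex manifold underlying all the $\fM_t$. Letting $t\to0$, we see that every subsheaf of a slope semi-stable sheaf has $c_1\cdot l\leq0$. Hence such a sheaf is semi-stable on a general fiber of $f$.

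Let $H$ be a $v$-generic polarization in a chamber whose closure contains $\alpha_{t_0}$, and let $G$ be the moduli space of $H$-Gieseker semi-stable sheaves with Mukai vector $v$. These sheaves are slope semi-stable for $\alpha_t$, $t\leq 2t_0$. We use three known results.

\begin{itemize}
\item[(G1)] $G$ is an irreducible normal projective variety of dimension $2g$ \cite{Yo,KLS}. It contains $\fM$ as a Zariski open subset.
\item[(G2)] There is a linear map $\mu:NS(M)_{\mathbb Q}\to{\rm Pic}(G)_{\mathbb Q}$. For a smooth curve $\Sigma$, the class $\mu(\Sigma)$ is that of the line bundle with fibers $\det R\Gamma(\Sigma,V\otimes K_\Sigma^{1/2})^{-1}$. There is a constant $C_v$ such that $\mu(x)^{2g}=C_v(x^2)^g$ for all $x$. This is the Fujiki relation, together with the fact that $\mu$ is isometric for the Beauville form; see \cite{OG,Yo} for primitive $v$ and \cite{PR} in general.
\item[(G3)] For rational $t\leq2t_0$ the class $\mu(\alpha_t)$ is semi-ample. The morphism defined by a large multiple identifies two sheaves exactly when they have the same pair $(V^{**},\zeta)$. Here $V^{**}$ is the double dual of the graded sheaf of a slope Jordan-H\"older filtration, and $\zeta$ is the $0$-cycle of the quotient of $V^{**}$ by the graded sheaf. This is due to Le Potier and J. Li \cite{JLi}; see \cite[Section 8.2]{HL}.
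\end{itemize}

Let $G\to\oM$ be the Stein factorization of the morphism in (G3) for $t=t_0$. We call the normal projective variety $\oM$ the Donaldson-Uhlenbeck compactification. The class $\mu(\alpha_{t_0})$ is ample on it. By (G3) and Zariski's main theorem, $\fM$ is an open subset of $\oM$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{codim}
The boundary $\oM\setminus\fM$ has complex codimension at least $2$.
\end{lem}

\subsection{Spectral covers}
The class $n\sigma+cl$ is nef, has square $2g-2>0$, and has degree at least $2$ on every curve of square zero. So it is base point free \cite{SD}, and
$$B=|n\sigma+cl|\cong\mathbb{CP}^g .$$
We write $D_b$ for the divisor given by $b\in B$, and $B_0$ for the set of smooth divisors. These are connected curves of genus $g$. A tangent vector $\nu$ at $b\in B_0$ is a normal field along $D_b$, and $\nu\mapsto\iota_\nu\Omega$ identifies $T_bB$ with $H^0(D_b,K_{D_b})$.

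The next two lemmas are a form of the construction of Friedman-Morgan-Witten \cite{FMW}. We include proofs because we allow arbitrary fibers and need the exact constants.

\begin{lem}\label{spectral}
There is a morphism $p:\oM\to B$ with $p^*\cO(1)=\mu(l)$ and the following property. If $V$ restricts to $\bigoplus_j\cO(q_j-\sigma(w))$ on a smooth fiber $M_w$, then the divisor $p(V)$ meets $M_w$ in the points $q_j$.
\end{lem}

\begin{proof}
Let $\mathbb V$ be a flat family over $S$ of sheaves parametrized by $G$. Consider the cone of the evaluation map $f^*Rf_*\mathbb V(\sigma)\to\mathbb V(\sigma)$ on $S\times M$. The complex $Rf_*\mathbb V(\sigma)$ is locally a complex of bundles in degrees $0,1$, of total rank $n$, and $\mathbb V$ has locally a resolution by two bundles. So the cone is locally a map between two bundles of equal rank. Its determinant is a canonical section of
$$\det\mathbb V(\sigma)\otimes f^*\big(\det Rf_*\mathbb V(\sigma)\big)^{-1}=\mathcal L\boxtimes\cO(n\sigma+cl).$$
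Here we used $\chi(V(\sigma))=n-c$, which shows that $Rf_*V(\sigma)$ has degree $-c$. Restricting to $S\times\{\sigma(w)\}$ gives $\mathcal L=\det R\Gamma(M_w,\mathbb V)^{-1}$.

If $V$ is semi-stable on a smooth fiber $M_w$, the section vanishes at $q\in M_w$ exactly when $H^0(M_w,V(\sigma(w)-q))\neq0$. By Atiyah's classification \cite{At} this happens for finitely many $q$. So the section is not identically zero on any slice, and defines a morphism $S\to B$ under which $\cO(1)$ pulls back to $\mathcal L$. The construction commutes with base change, and therefore descends from the Quot scheme to $G$.

Finally, $2\mu(\alpha_{t_0})=\mu(l)+\mu(\alpha_{2t_0})$, and both summands are nef. Hence $p$ contracts every curve contracted by $G\to\oM$, and factors through $\oM$.
\end{proof}

We call $p(V)$ the spectral cover of $V$. It differs from the spectral cover used in \cite{FMW,DJZ} only by fibers of $f$. The Jacobian of a smooth curve $D$ is $H^1(D,\mathbb R)/H^1(D,\mathbb Z)$. We denote by $\Theta$ its theta class, and also the flat K\"ahler form in this class. The corresponding norm of a harmonic $1$-form $\xi$ is given by $|\xi|^2=\int_D\xi\wedge\star\xi$.

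\begin{lem}\label{jacobian}
The set $p^{-1}(B_0)$ lies in $\fM$, and is the relative Picard variety of line bundles $L$ on the curves $D_b$ with $\chi(L)=c+n$. On each of its fibers, $\mu(x)$ restricts to $(x\cdot l)\Theta$. If $\xi\in H^1(D_b,\mathbb R)$ is a vertical vector and $X$ is a tangent vector with $dp(X)=\nu$, then
\begin{equation}\label{pairing}
\Omega_\fM(\xi,X)=\pm\int_{D_b}\xi\wedge\iota_\nu\Omega .
\end{equation}
In particular the fibers are Lagrangian.
\end{lem}

\begin{proof}
Given $L$ on $D=D_b$, the sheaf $W=f_*L$ is a bundle of rank $n$ and degree $c$. Define $V_L$ by the exact sequence
\begin{equation}\label{kernel}
0\to V_L^*(-\sigma)\to f^*W\to L\to0 .
\end{equation}
It is locally free, with $c_1=0$ and $c_2=c$. If $D$ meets a smooth fiber in distinct points $q_j$, then $V_L$ restricts to $\bigoplus\cO(q_j-\sigma(w))$ there. A saturated subsheaf with $c_1\cdot l\geq0$ restricts on a general fiber to the sum of some of these line bundles. As $D$ is irreducible, it has rank $0$ or $n$. Thus all other subsheaves have $c_1\cdot l<0$. So $V_L$ is stable for small $t$, and hence lies in $\fM$. The divisor $p(V_L)$ contains $D$ and has the same class, so it equals $D$.

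Put $K=V_L^*(-\sigma)$. By \eqref{kernel} the map $R^1f_*K\to R^1f_*f^*W$ is an isomorphism. By relative duality, so is $W^*\to f_*K^*$. Thus the first map in \eqref{kernel} is dual to the evaluation map of $K^*$, and $V_L$ determines $L$. The construction works in families, so it gives an injective holomorphic map from the relative Picard variety to $\fM$. The dimensions agree, so this is an open embedding. Its image is proper over $B_0$ and $\oM$ is irreducible, so the image is $p^{-1}(B_0)$.

Let $\mathbb L$ be a local Poincar\'e bundle, $i$ the inclusion of its support, and $\mathbb W=f_*\mathbb L$. Then
\begin{equation}\label{chern}
\ch(\mathbb V^*)=e^\sigma\big(f^*\ch(\mathbb W)-\ch(i_*\mathbb L)\big).
\end{equation}
Over a fiber $J$ of $p$, normalize $\mathbb L$ to be trivial along $J\times\{{\rm pt}\}$. The part of $\ch(\mathbb L)$ in $H^2(J)\otimes H^*(D)$ is $-\Theta\otimes[{\rm pt}]$ \cite[Chapter VIII]{ACGH}. By Grothendieck-Riemann-Roch, the corresponding part of \eqref{chern} is
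$$-\Theta\otimes e^\sigma(l-[{\rm pt}])=-\Theta\otimes l .$$
Hence $\mu(x)|_J=(x\cdot l)\Theta$.

To compute $\Omega_\fM$, use \eqref{chern} in Dolbeault cohomology over a small ball in $B_0$. The Riemann-Roch formula holds there \cite{OTT}, and gives
$$\ch_2(i_*\mathbb L)=i_*\big(c_1(\mathbb L)-\tfrac12(n\sigma+cl)\big).$$
Terms containing a $(1,1)$-class of $M$ contribute nothing to the second integral in \eqref{fiberint}, and neither does $f^*\ch(\mathbb W)$. So $\Omega_\fM$ is the integral of $c_1(\mathbb L)\wedge\Omega$ along the curves $D_b$. Choose a metric on $\mathbb L$ whose curvature along $D_b$ does not depend on the point of $J$. Then the contraction of $c_1(\mathbb L)$ with $\xi$ restricts on $D_b$ to a closed form representing $\pm\xi$. Since $\Omega$ vanishes on $D_b$, we obtain \eqref{pairing}.
\end{proof}

Let $\omega_{FS}\in c_1(\cO(1))$ be a Fubini-Study form on $B$, with distance $d_{FS}$. Let $\chi\in\mu(\alpha_{t_0})$ be a multiple of a Fubini-Study form on $\oM$. Our reference K\"ahler forms on $\oM$ are
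\begin{equation}\label{reference}
\theta_t=\Big(1-\frac t{t_0}\Big)p^*\omega_{FS}+\frac t{t_0}\chi\ \in\ \mu(\alpha_t).
\end{equation}

\subsection{The McLean metric}\label{mclean}
The McLean metric on $B_0$ is
$$|\nu|^2=\int_{D_b}|\re\iota_\nu\Omega|^2 .$$
It depends only on the conformal structure of $D_b$. We denote its K\"ahler form by $\omega_B$, and its Riemannian distance on $B_0$ by $d_B$. By \eqref{pairing}, it is the metric dual to $\Theta$ under $\re\Omega_\fM$.

We extend this norm to the singular divisors. By generic smoothness and Noetherian induction, $B$ is a finite disjoint union of smooth locally closed subvarieties, called strata, with the following property. Over a stratum $S$ the universal divisor is $\sum m_j\mathcal D_j$, where the normalization of $\bigcup\mathcal D_j$ is smooth over $S$ and restricts over each $b\in S$ to the normalization of the support of $D_b$. We take $B_0$ as the open stratum. Write $\tilde D_j$ for the fiber over $b$ of the normalization of $\mathcal D_j$. A vector $\nu\in T_bS$ determines a holomorphic $1$-form $\iota_\nu\Omega$ on each $\tilde D_j$, and we put
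\begin{equation}\label{stratumnorm}
|\nu|^2=\sum_jm_j\int_{\tilde D_j}|\re\iota_\nu\Omega|^2 .
\end{equation}
This is a smooth semi-positive Hermitian form on $S$. Let $\omega_S$ be the associated $(1,1)$-form.

All these forms have a common potential. Fix a Hermitian metric on $\cO(n\sigma+cl)$, and for a non-zero section $s$ set
\begin{equation}\label{mahler}
\Phi(s)=\frac14\int_M\log|s|^2\ \Omega\wedge\overline\Omega .
\end{equation}

\begin{lem}\label{potential}
The function $\Phi$ is locally H\"older continuous and plurisubharmonic. If $s_b$ is a local holomorphic family of sections defining $D_b$, then on each stratum
$$\omega_S=\frac1{2\pi}dd^c\big(\Phi(s_b)|_S\big).$$
The measure $\omega_B^g$ on $B_0$ has total mass one.
\end{lem}

\begin{proof}
The uniform form of Skoda's integrability theorem gives $\beta\in(0,1)$ such that $\int_M|s|^{-\beta}\Omega\wedge\overline\Omega$ is bounded on compact sets of non-zero sections. On such a set,
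$$\Phi(s')-\Phi(s)\leq\frac12\int_M\log\Big(1+\frac{\|s'-s\|_{C^0}}{|s|}\Big)\Omega\wedge\overline\Omega\leq C\|s'-s\|_{C^0}^\beta .$$
Plurisubharmonicity is clear. By the Poincar\'e-Lelong formula on $S\times M$, the current $\frac1{2\pi}dd^c(\Phi|_S)$ is the push-forward of $\frac14\sum m_j[\mathcal D_j]\wedge\Omega\wedge\overline\Omega$, because the curvature term has zero product with $\Omega\wedge\overline\Omega$. Integration along the normalized curves gives \eqref{stratumnorm}.

Finally, $\Phi(\lambda s)=\Phi(s)+\log|\lambda|^2$. So $\omega_B$ extends to a current in $c_1(\cO(1))$ with continuous potentials. Its Monge-Amp\`ere measure has mass one and does not charge $B\setminus B_0$.
\end{proof}

\subsection{Singular K\"ahler-Einstein metrics}
We state the three analytic results that we quote. In the first two, $(Y,\omega_Y)$ is a compact K\"ahler manifold of dimension $m$, and $A>0$.

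\begin{thm}[\cite{EGZ,BEGZ,DGG}]\label{linfty}
Let $\theta$ be a smooth closed $(1,1)$-form with $0\leq\theta\leq A\omega_Y$ and $\int_Y\theta^m>0$. Let $\mathfrak n\leq A\omega_Y^m$ be a probability measure. There is a unique $\theta$-plurisubharmonic function $\varphi$ with $\sup\varphi=0$ whose non-pluripolar Monge-Amp\`ere measure is $(\int_Y\theta^m)\,\mathfrak n$. It is bounded by a constant depending only on $Y$, $\omega_Y$ and $A$.
\end{thm}

\begin{thm}[Guo-Phong-Song-Sturm \cite{GPSS}]\label{gpss}
Let $h\geq0$ be a continuous function on $Y$ whose zeros lie in a divisor. There are $q>1$ and $C$, depending only on $Y$, $\omega_Y$, $A$ and $h$, with the following property. Suppose that $\omega$ is a K\"ahler form with $[\omega]\cdot[\omega_Y]^{m-1}\leq A$, and that $\mathfrak n=\omega^m/\int_Y\omega^m$ satisfies $h\omega_Y^m\leq\mathfrak n\leq A\omega_Y^m$. Then for all smooth $u$,
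$$\Big(\int_Y|u|^{2q}\,\mathfrak n\Big)^{1/q}\leq C\int_Y\big(|du|_\omega^2+u^2\big)\,\mathfrak n .$$
\end{thm}

A normal projective variety with canonical singularities and trivial canonical bundle has, in each K\"ahler class, a unique singular Ricci-flat metric with bounded potentials \cite{EGZ}. It is obtained by applying Theorem \ref{linfty} on a resolution.

\begin{thm}[Chen-Chiu-Hallgren-Sz\'ekelyhidi-T\^o-Tosatti \cite{CCH}]\label{current}
Such a singular Ricci-flat metric dominates a smooth K\"ahler form on the variety.
\end{thm}

\section{The main theorems}

We keep the notation of Section 2. In particular $n\geq2$ and $c\geq2n$ are arbitrary, and nothing is assumed about the singular fibers of $f$. Let $d_t$ be the Riemannian distance of the $L^2$ metric on $\fM=\fM_t$, and let $\fm$ be its volume measure, normalized to have mass one.

\begin{thm}\label{thm-main}
Let $M$ be a projective elliptic K3 surface with a section, and let $p:\fM\to B=|n\sigma+cl|$ be the spectral map. Then the following hold.
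\begin{itemize}
\item[i)] The completion of $(B_0,d_B)$ is $B\cong\mathbb{CP}^g$. There are $C,\beta>0$ with
$$C^{-1}d_{FS}\leq d_B\leq Cd_{FS}^{\,\beta},$$
and $B\setminus B_0$ has Hausdorff dimension at most $2g-2$ with respect to $d_B$.
\item[ii)] We have
$$\lim_{t\to0}\ \sup_{x,y\in\fM}\big|d_t(x,y)-d_B(p(x),p(y))\big|=0 .$$
\item[iii)] As $t\to0$, the spaces $(\fM_t,d_t,\fm)$ converge to $(\mathbb{CP}^g,d_B,\omega_B^g)$ in the measured Gromov-Hausdorff sense.
\end{itemize}
\end{thm}

No subsequence is taken, and the limit does not depend on $\alpha$. The next theorem describes the metric over the smooth spectral covers.

\begin{thm}\label{thm-main2}
There is a closed semi-positive $(1,1)$-form $\omega_V$ of rank $g$ on $p^{-1}(B_0)$, independent of $t$ and equal to $\Theta$ on each fiber, such that
$$\omega_t^{SF}=t\,\omega_V+\frac{\kappa_t}t\,p^*\omega_B$$
and $\sqrt{\kappa_t}\,\Omega_\fM$ form a hyperk\"ahler structure. For each compact $K\subset B_0$ there is $\delta>0$ such that, for every $k\geq0$ and all small $t$,
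$$\|\oMt-\omega_t^{SF}\|_{C^k(p^{-1}(K))}\leq C_{K,k}\,e^{-\delta/\sqrt t}.$$
The norms are taken with respect to a fixed metric.
\end{thm}

Both theorems rest on the following global description of the $L^2$ metric.

\begin{thm}\label{thm-main3}
The variety $\oM$ has canonical singularities and trivial canonical bundle. For $0<t\leq t_0$, the form $\oMt$ is the restriction to $\fM$ of the singular Ricci-flat metric in the class $\mu(\alpha_t)$. Moreover:
\begin{itemize}
\item[i)] $\oMt=\theta_t+dd^c\varphi_t$, where $|\varphi_t|\leq C$.
\item[ii)] ${\rm Vol}(\fM_t)={\rm Vol}(M,\omega_t)^g/g!$.
\item[iii)] The measure $\fm$ does not depend on $t$, and $p_*\fm=\omega_B^g$.
\end{itemize}
\end{thm}

\subsection{Strominger-Yau-Zaslow mirror symmetry for moduli spaces}
Assume here for simplicity that the fibers of $f$ are irreducible. By \cite[Section 3.1]{DJZ}, the mirror of the collapsing family is, up to scale, the manifold $M$ with
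$$\check\omega=\re\Omega,\qquad \check\Omega=\omega'-i\,{\rm Im}\,\Omega,$$
where $\omega'$ is a fixed Ricci-flat K\"ahler form. The cycles calibrated by $\re\check\Omega$ are the effective divisors of $M$. So $B$ is the space of all special Lagrangian cycles of the mirror in the class $n\sigma+cl$, with multiplicities allowed. The norm $|\nu|^2=\int|\iota_\nu\check\omega|^2$ is the one introduced by McLean \cite{McL}. A fiber of $p$ over $B_0$ is a torsor for the group of flat $U(1)$-connections on the cycle, and $\omega_t^{SF}$ is locally a rescaling of Hitchin's metric \cite{Hi} on the space of cycles with flat connections. Our results therefore take the following form.

\begin{cor}
In the adiabatic limit, the moduli space of anti-self-dual connections with its $L^2$ metric converges to the space of special Lagrangian cycles of the mirror with the completed McLean metric. Over the smooth cycles, the $L^2$ metric and the semi-flat metric of the mirror moduli space agree to all orders in $t$.
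\end{cor}

\subsection{Remarks}

\begin{rk}
The condition $c\geq2n$ is no restriction. A slope stable bundle $V$ of rank $n\geq2$ with $c_1=0$ has $h^0=h^2=0$, so $2n-c=\chi(V)\leq0$.
\end{rk}

\begin{rk}
By Proposition \ref{paths} below, $d_B$ is the length metric of the norms \eqref{stratumnorm} on all of $B$. This shows what the limit remembers about bubbles. The form $\frac14f_*(\Omega\wedge\overline\Omega)$ is the limit metric of the collapsing K3 surface on $N$. So a smooth fiber occurring in a spectral cover with multiplicity $m_j$ contributes $m_j$ times the squared speed of its base point. In other words, the fiber components of a spectral cover, which include the type III bubbles of \cite{DJZ}, are particles on the collapsed surface whose masses are their multiplicities.
\end{rk}

\begin{rk}
The proof gives no rate in Theorem \ref{thm-main} ii). It also uses the algebraic compactification of the moduli space, and so does not cover structure groups other than $SU(n)$.
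\end{rk}

\section{The proof of Theorem \ref{thm-main}}

In this section we assume Theorems \ref{thm-main2} and \ref{thm-main3}, and four propositions which are proved later. The first collects the estimates that hold on all of $\fM$, and is proved in Section \ref{uniformsection}. Preimages under $p$ are now taken in $\fM$.

\begin{prop}\label{uniform}
The following hold uniformly for $0<t\leq t_0/2$.
\begin{itemize}
\item[i)] $p^*\omega_{FS}\leq C\oMt$ on $\fM$.
\item[ii)] There is $\lambda>0$ such that every $d_t$-ball of radius $r\leq1$ has $\fm$-measure at least $C^{-1}r^\lambda$.
\item[iii)] Let $U'\Subset U\subset B$ be open sets. If $F\geq0$ is bounded, locally Lipschitz and $\oMt$-subharmonic on $p^{-1}(U)$, then
$$\sup_{p^{-1}(U')}F\leq C_{U,U'}\,\|F\|_{L^2(p^{-1}(U),\fm)} .$$
\end{itemize}
\end{prop}

The other three concern only the McLean metric, and are proved in Section \ref{discsection}.

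\begin{prop}\label{holder}
There are $C,\beta>0$ with $d_B\leq Cd_{FS}^{\,\beta}$ on $B_0$. Hence $d_B$ extends continuously to $B\times B$.
\end{prop}

\begin{prop}\label{paths}
Let $\gamma:[0,1]\to B$ be Lipschitz with respect to $d_{FS}$. For almost every $s$, the vector $\gamma'(s)$ is tangent to the stratum containing $\gamma(s)$. If its norm \eqref{stratumnorm} is at most $L$ almost everywhere, then $d_B(\gamma(0),\gamma(1))\leq L$.
\end{prop}

\begin{prop}\label{flux}
Let $S$ be a stratum, $b\in S$, $\nu\in T_bS$ and $\epsilon>0$. There is a holomorphic function $Z$ on a neighborhood $U$ of $b$ in $B$ such that
$$|d\,\re Z|_{\omega_B}\leq1\ \text{ on }U\cap B_0,\qquad d\,\re Z(\nu)\geq|\nu|-\epsilon .$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $t\to0$ in Proposition \ref{uniform} i). By Theorem \ref{thm-main2} we get $\omega_{FS}\leq C\omega_B$ on $B_0$, so $d_{FS}\leq Cd_B$. With Proposition \ref{holder}, this identifies the completion with $B$. Proposition \ref{paths}, applied to coordinate segments, shows that on each stratum the identity is locally Lipschitz from $d_{FS}$ to $d_B$. The strata other than $B_0$ have real dimension at most $2g-2$, and i) follows.

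\smallskip
\emph{The upper bound in ii).} Fix $\epsilon\in(0,1)$. By Proposition \ref{uniform} ii) and Theorem \ref{thm-main3} iii), there is a compact set $K\subset B_0$, independent of $t$, such that $\fm(\fM\setminus p^{-1}(K))$ is less than the measure of any $d_t$-ball of radius $\epsilon$. So for every $x\in\fM$ there is $x'\in p^{-1}(K)$ with $d_t(x,x')<\epsilon$. By Propositions \ref{uniform} i) and \ref{holder},
$$d_B(p(x),p(x'))\leq C\epsilon^\beta .$$

Choose a finite $\epsilon$-dense subset of $K$, and join each pair of its points by a path in $B_0$ whose length is within $\epsilon$ of their distance. Any two points of $K$ are then joined by a path of length at most their distance plus $5\epsilon$, inside a fixed compact subset of $B_0$. Over this subset Theorem \ref{thm-main2} applies. The horizontal lift of a path has length $1+o(1)$ times that of the path, and the fibers of $p$ have diameter $O(\sqrt t)$. Hence, for small $t$ and all $x,y\in\fM$,
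$$d_t(x,y)\leq d_B(p(x),p(y))+C(\epsilon+\epsilon^\beta).$$

\smallskip
\emph{The lower bound in ii).} Suppose that it fails. After passing to a subsequence, there are $t_k\to0$ and paths $\gamma_k:[0,1]\to\fM$ of constant $d_{t_k}$-speed $L_k\to L$, such that the end points of $p\circ\gamma_k$ converge to $b_0$ and $b_1$, and $L<d_B(b_0,b_1)$. By Proposition \ref{uniform} i), the paths $p\circ\gamma_k$ are uniformly Lipschitz for $d_{FS}$. So we may assume that they converge uniformly to a Lipschitz path $\gamma$ from $b_0$ to $b_1$.

Let $s$ be a parameter at which $\nu=\gamma'(s)$ exists and is tangent to the stratum through $b=\gamma(s)$. Take $Z$ and $U$ from Proposition \ref{flux}. After shrinking $U$ we may assume that $dZ$ is bounded. On $p^{-1}(U)$ consider
$$F_t=\Big(|d(\re Z\circ p)|^2_{\oMt}-1\Big)_+ .$$
The function $\re Z\circ p$ is harmonic and the metric is Ricci-flat, so $F_t$ is subharmonic by the Bochner formula. It is uniformly bounded by Proposition \ref{uniform} i). By Theorem \ref{thm-main2}, it tends to zero at each point of $p^{-1}(U\cap B_0)$, which has full measure in $p^{-1}(U)$. Thus $\|F_t\|_{L^2(\fm)}\to0$. Proposition \ref{uniform} iii) now shows that $F_t\to0$ uniformly over a smaller neighborhood of $b$.

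It follows that, on a fixed interval around $s$, the functions $\re Z\circ p\circ\gamma_k$ have Lipschitz constant at most $L+o(1)$. In the limit we obtain $|\nu|-\epsilon\leq d\,\re Z(\nu)\leq L$. As $\epsilon$ is arbitrary, $|\gamma'|\leq L$ almost everywhere. Proposition \ref{paths} gives $d_B(b_0,b_1)\leq L$, a contradiction.

\smallskip
Finally, $p(\fM)$ contains the dense set $B_0$, and $p_*\fm=\omega_B^g$. So ii) implies iii).
\end{proof}

\section{The Monge-Amp\`ere equation for the $L^2$ metric}

In this section we prove Theorem \ref{thm-main3}. The first step is the classical description of the $L^2$ form as a curvature form; see \cite{DK,ST}, and \cite{BS} for its extension as a current.

\begin{lem}\label{curvature}
There is a $\theta_t$-plurisubharmonic function $\varphi_t$ on $\oM$, smooth on $\fM$, such that $\oMt=\theta_t+dd^c\varphi_t$ on $\fM$.
\end{lem}

\begin{proof}
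Let $\Sigma\subset M$ be a smooth curve. The first Chern form of $\mathbb A$ vanishes. So by \cite{BGS}, the Quillen metric on $\det R\Gamma(\Sigma,\mathbb A)^{-1}$ has first Chern form $-\int_\Sigma\ch_2(\mathbb A)$. By Grothendieck-Riemann-Roch, this line bundle equals $2n\mu(\Sigma)$ in ${\rm Pic}(\fM)_{\mathbb Q}$.

Choose a smooth fiber $M_w$ and a smooth curve $\Sigma$ in a class $k\alpha$. As currents,
$$\omega_t=[M_w]+\frac tk[\Sigma]+dd^c\phi$$
for some $\phi\in L^1(M)$. Insert this in \eqref{fiberint}. The last term contributes $dd^c$ of the smooth function $-\frac1{2n}\int_M\phi\,\ch_2(\mathbb A)$. Hence $\oMt$ is the first Chern form of a smooth metric on the real line bundle $\mu(l)+t\mu(\alpha)$ over $\fM$. The same is true of $\theta_t$, so the two forms differ by $dd^c\varphi_t$ for a smooth function $\varphi_t$.

Plurisubharmonic functions on a normal variety extend across analytic sets of codimension two \cite{GR}. By Lemma \ref{codim}, $\varphi_t$ extends to $\oM$.
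\end{proof}

A priori $\varphi_t$ could have poles along the boundary. The next lemma is what excludes them.

\begin{lem}\label{mass}
We have
$$\int_\fM\oMt^{2g}=\frac{(2g)!}{g!}\,\kappa_t^g=\mu(\alpha_t)^{2g}.$$
The measure $\fm$ does not depend on $t$, and $p_*\fm=\omega_B^g$.
\end{lem}

\begin{proof}
By Lemma \ref{linear}, the metrics induced by $\oMt$ on the vertical space of $p$ and on the quotient space are dual under $\sqrt{\kappa_t}\,\re\Omega_\fM$. The product of their volume elements is the same for every dual pair of metrics. The pair $\Theta$, $\kappa_t\omega_B$ is one such pair, by \eqref{pairing}. Thus on $p^{-1}(B_0)$,
$$\oMt^{2g}=\binom{2g}g\kappa_t^g\ \Theta^g\wedge p^*\omega_B^g .$$
The complement of $p^{-1}(B_0)$ has measure zero, $\int\Theta^g=g!$ on each fiber, and $\int_{B_0}\omega_B^g=1$ by Lemma \ref{potential}. This gives the first equality and the claims about $\fm$.

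By (G2), $\mu(\alpha_t)^{2g}=C_v(2\kappa_t)^g$. We compare the coefficients of $t^g$. On the right it is $2^gC_v$. On the left, by Lemmas \ref{spectral} and \ref{jacobian}, it is
$$\binom{2g}g\mu(l)^g\mu(\alpha)^g=\binom{2g}gg!=\frac{(2g)!}{g!}.$$
This gives the second equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main3}]
Parts ii) and iii) are contained in Lemma \ref{mass}. Let $Y\to\oM$ be a projective resolution which is an isomorphism over $\fM$, and fix a K\"ahler form $\omega_Y$. The form $\Omega_\fM^g$ has no zeros on $\fM$, so by Lemma \ref{codim} it trivializes the canonical sheaf of $\oM$. It is square integrable by Lemma \ref{mass}, so it extends holomorphically to $Y$. Hence $\oM$ has canonical singularities, and $\fm$ is a smooth measure on $Y$ whose density vanishes only along a divisor.

Pull $\theta_t$ and $\varphi_t$ back to $Y$, and normalize $\sup\varphi_t=0$. The non-pluripolar Monge-Amp\`ere measure of $\varphi_t$ equals $\oMt^{2g}$ on $\fM$, and has no mass on $Y\setminus\fM$. By Lemma \ref{mass} it is $(\int_Y\theta_t^{2g})\,\fm$. So $\varphi_t$ is the solution given by Theorem \ref{linfty}. The forms $\theta_t$ are bounded above by a fixed multiple of $\omega_Y$, and therefore $|\varphi_t|\leq C$.
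\end{proof}

\section{A Sobolev inequality and a Schwarz lemma}\label{uniformsection}

The goal of this section is Proposition \ref{uniform}. We write $m=2g$ and $\omega=\oMt$, and regard $\omega$ also as a current with bounded potentials on the resolution $Y$. Integration by parts for bounded quasi-plurisubharmonic functions on $Y$ is then permitted.

Take sections of a multiple of $\mu(\alpha_{t_0})$ whose common zero set is $\oM\setminus\fM$. The logarithm of the sum of their squared norms, suitably normalized, is a smooth function $\rho\leq0$ on $\fM$. It tends to $-\infty$ at the boundary and satisfies $dd^c\rho\geq-\chi$. The following cut-off functions are standard (cf. \cite{So}).

\begin{lem}\label{cutoff}
The functions $\zeta_j=\max(1+\rho/j,0)$ are Lipschitz with compact support in $\fM$, and increase to $1$. For fixed $t$, we have $\int_\fM|d\zeta_j|_\omega^2\,\fm\to0$.
\end{lem}

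\begin{proof}
Put $\rho_j=\max(\rho,-j)$, so that $\zeta_j=1+\rho_j/j$. Then
$$\int_Yd\rho_j\wedge d^c\rho_j\wedge\omega^{m-1}\leq\int_Y(-\rho_j)(dd^c\rho_j+\chi)\wedge\omega^{m-1}\leq j\,[\chi]\cdot[\theta_t]^{m-1}.$$
Dividing by $j^2$ proves the last claim. The others are clear.
\end{proof}

\begin{lem}\label{sobolev}
There are $q>1$ and $C$, independent of $t$, such that for every Lipschitz function $u$ with compact support in $\fM$,
$$\Big(\int_\fM|u|^{2q}\,\fm\Big)^{1/q}\leq C\int_\fM\big(|du|_\omega^2+u^2\big)\,\fm .$$
\end{lem}

\begin{proof}
We may assume that $u$ is smooth. Fix $t$. For $0<\epsilon<1/2$, Yau's theorem gives a K\"ahler form $\omega_\epsilon$ on $Y$ in the class of $\theta_t+\epsilon\omega_Y$, whose normalized volume form is
$$(1-\epsilon)\,\fm+\epsilon\,\omega_Y^m\Big/\int_Y\omega_Y^m .$$
Theorem \ref{gpss} applies to $\omega_\epsilon$, with $h=\frac12\fm/\omega_Y^m$ and with constants independent of $t$ and $\epsilon$. So it is enough to show that, as $\epsilon\to0$,
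\begin{equation}\label{energyconv}
\int_Ydu\wedge d^cu\wedge\omega_\epsilon^{m-1}\to\int_Ydu\wedge d^cu\wedge\omega^{m-1}.
\end{equation}

Put $\omega'=\omega+\epsilon\omega_Y$. By Theorem \ref{linfty}, $\omega_\epsilon-\omega'=dd^c\psi$ with $\psi$ bounded independently of $\epsilon$. Both $\omega_\epsilon^m$ and $\omega'^m$ converge to $\omega^m$ in total variation. For the second, this holds because $\omega'^m\geq\omega^m$ and the total masses converge. Therefore
$$\sum_{a=0}^{m-1}\int_Yd\psi\wedge d^c\psi\wedge\omega_\epsilon^a\wedge\omega'^{\,m-1-a}=\int_Y\psi\,(\omega'^m-\omega_\epsilon^m)\to0 .$$
Let $T=\sum_{a=0}^{m-2}\omega_\epsilon^a\wedge\omega'^{\,m-2-a}$. Integration by parts gives
$$\int_Ydu\wedge d^cu\wedge(\omega_\epsilon^{m-1}-\omega'^{\,m-1})=\int_Ydu\wedge d^c\psi\wedge dd^cu\wedge T .$$
Since $u$ has compact support in $\fM$, the forms $du\wedge d^cu$ and $\pm dd^cu$ are at most $C_{u,t}\,\omega'$. By the Cauchy-Schwarz inequality, the right side is bounded by a constant times
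$$\Big(\int_Y\omega'^2\wedge T\Big)^{1/2}\Big(\int_Yd\psi\wedge d^c\psi\wedge\omega'\wedge T\Big)^{1/2},$$
which tends to zero. As $\omega'\to\omega$ smoothly on the support of $u$, we obtain \eqref{energyconv}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniform}]
i) We follow \cite[Lemma 3.1]{To}, with a barrier. Let $\tau=\tr_\omega\,p^*\omega_{FS}$ and $\Delta=\tr_\omega dd^c$. By Theorems \ref{thm-main3} and \ref{current}, $\tau$ is bounded on $\fM$ for each fixed $t$. Since $\omega$ is Ricci-flat, the Chern-Lu inequality gives $\Delta\log\tau\geq-A\tau$ wherever $\tau>0$, with $A$ depending only on $\omega_{FS}$. Also
$$\Delta\varphi_t=m-\tr_\omega\theta_t,\qquad \tr_\omega\theta_t\geq\tau/2,$$
by \eqref{reference}. For $0<\epsilon\leq t/t_0$ we have $\epsilon\Delta\rho\geq-\tr_\omega\theta_t$. So the function
$$Q=\log\tau-(2A+3)\varphi_t+\epsilon\rho$$
satisfies $\Delta Q\geq\tau-C$. It tends to $-\infty$ at the boundary, so it attains a maximum in $\fM$, and there $\tau\leq C$. As $\varphi_t$ is uniformly bounded and $\rho\leq0$, we get $Q\leq C$ everywhere. Letting $\epsilon\to0$ gives $\tau\leq C$.

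ii) Fix $x\in\fM$, and let $V(r)$ be the measure of the ball of radius $r\leq1$ about $x$. Apply Lemma \ref{sobolev} to $\zeta_j\,(r-d_t(x,\cdot))_+$, and let $j\to\infty$ using Lemma \ref{cutoff}. We obtain
$$V(r)\geq C^{-1}r^2\,V(r/2)^{1/q}.$$
Iterate this inequality. Since $x$ is a smooth point, $V(2^{-k}r)^{q^{-k}}\to1$ as $k\to\infty$. Hence $V(r)\geq C^{-1}r^{2q/(q-1)}$.

iii) Let $\eta$ be the pull-back of a smooth function with compact support in $U$, and let $k\geq1$. Testing the inequality $\Delta F\geq0$ with $\eta^2\zeta_j^2F^{2k-1}$ gives
$$\int|d(\eta\zeta_jF^k)|^2\,\fm\leq C\int F^{2k}|d(\eta\zeta_j)|^2\,\fm ,$$
with $C$ independent of $k$. We apply Lemma \ref{sobolev} and let $j\to\infty$. Since $F$ is bounded, Lemma \ref{cutoff} gives
$$\Big(\int(\eta F^k)^{2q}\,\fm\Big)^{1/q}\leq C\int\big(\eta^2+|d\eta|_\omega^2\big)F^{2k}\,\fm .$$
By i), $|d\eta|_\omega$ is at most a uniform multiple of the Fubini-Study gradient of $\eta$. Moser iteration over a nested family of open sets between $U'$ and $U$ finishes the proof.
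\end{proof}

\section{The proof of Theorem \ref{thm-main2}}

The statement is local on $B_0$. Let $U_r$ be concentric coordinate balls of radius $r$, with $U_4\Subset B_0$, and write $\omega=\oMt$. Over $U_4$ the torus $T=H^1(D_b,\mathbb R)/H^1(D_b,\mathbb Z)$ acts holomorphically, by tensoring with flat line bundles. It acts simply transitively on the fibers of $p$, and preserves $\fm$. Let $\xi_1,\dots,\xi_{2g}$ be the vector fields given by a basis of the lattice, and let a bar denote the average over $T$. By Lemma \ref{linear}, the lower bound of Proposition \ref{uniform} i) in the base direction gives an upper bound in the fiber direction,
\begin{equation}\label{short}
|\xi_a|_\omega^2\leq C\kappa_t\leq Ct .
\end{equation}

We first define $\omega_V$. The form $\bar\chi/t_0$ is invariant, and equals $\Theta$ on the fibers by Lemma \ref{jacobian}. Let $\mathcal H$ be the orthogonal complement of the vertical spaces with respect to $\bar\chi$. Let $\omega_V$ be the $(1,1)$-form with kernel $\mathcal H$ which equals $\Theta$ on the fibers. The $1$-forms $\iota_{\xi_a}\bar\chi$ are closed, and the functions $\bar\chi(\xi_a,\xi_b)$ are constant. So $\omega_V$ is a combination of products of closed forms with constant coefficients, and is closed. It does not depend on the choice of ball. By Theorem \ref{thm-main3}, $\bar\omega-t\bar\chi/t_0$ is pulled back from $U_4$, and hence
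\begin{equation}\label{average}
\iota_{\xi_a}\bar\omega=t\,\iota_{\xi_a}\omega_V .
\end{equation}

\begin{lem}\label{ddbar}
Over $U_3$ we have $\omega-\bar\omega=dd^cu$, where $\bar u=0$ and $|u|+|\xi_au|\leq C$.
\end{lem}

\begin{proof}
Write $\chi-\bar\chi=d\beta$ with $\beta$ real and $\bar\beta=0$ (cf. \cite[Section 3]{GTZ}). The form $\beta^{0,1}$ is $\bar\partial$-closed. Translations act trivially on the Dolbeault cohomology of a torus, so its class on each fiber equals that of its average, which is zero. Since $H^1(p^{-1}(U_4),\cO)=H^0(U_4,R^1p_*\cO)$, the form $\beta^{0,1}$ is $\bar\partial$-exact. Hence $\chi-\bar\chi=dd^cu_0$, and we may take $\bar u_0=0$.

Put $u=(t/t_0)u_0+\varphi_t-\bar\varphi_t$. It is uniformly bounded over $U_3$. By \eqref{short}, its Laplacian along the flat fibers is uniformly bounded too. The gradient estimate for the Poisson equation then bounds $\xi_au$.
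\end{proof}

\begin{lem}\label{decay}
There is $\delta>0$ such that the functions $v_a=\xi_au$ satisfy $|v_a|+|dv_a|_\omega\leq Ce^{-\delta/\sqrt t}$ over $U_1$.
\end{lem}

\begin{proof}
The Lie derivative of $\omega$ along $\xi_a$ is $dd^cv_a$, and $\xi_a$ preserves $\omega^{2g}$. So $v_a$ is harmonic. Let $\Lambda(r)$ be the supremum of $|v_a|$ over $U_r$. By Proposition \ref{uniform} i), a geodesic ball of radius $R\sqrt t$ centered over $U_r$ lies over $U_{r+C_1R\sqrt t}$. It is therefore relatively compact in $\fM$, provided that $r+C_1R\sqrt t\leq3$. The Cheng-Yau estimate \cite{CY} for Ricci-flat metrics gives, over $U_r$,
$$|dv_a|_\omega\leq\frac C{R\sqrt t}\,\Lambda(r+C_1R\sqrt t).$$
The function $v_a$ has mean zero on each fiber, and by \eqref{short} the fibers have intrinsic diameter at most $C\sqrt t$. Hence
$$\Lambda(r)\leq\frac{C_2}R\,\Lambda(r+C_1R\sqrt t).$$
Take $R=eC_2$, and iterate from $r=2$ for as long as the radius is at most $3$. The number of steps is comparable to $1/\sqrt t$, and $\Lambda(3)\leq C$. So $\Lambda(2)\leq Ce^{-\delta/\sqrt t}$. One more application of the Cheng-Yau estimate, on balls of a fixed radius, bounds the gradient over $U_1$.
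\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main2}]
We work over $U_1$, and decrease $\delta$ to absorb powers of $t$. We have $I\xi_a=\sum_bc_{ab}\xi_b$ for smooth functions $c_{ab}$ on the base. Cartan's formula and \eqref{average} give
$$\iota_{\xi_a}\omega-t\,\iota_{\xi_a}\omega_V=\iota_{\xi_a}dd^cu=d^cv_a+\frac12\,d\Big(\sum_bc_{ab}v_b\Big).$$
By Lemma \ref{decay} and Proposition \ref{uniform} i),
\begin{equation}\label{contraction}
|\iota_{\xi_a}\omega-t\,\iota_{\xi_a}\omega_V|_\omega\leq Ce^{-\delta/\sqrt t}.
\end{equation}
Evaluate this on the vectors $\xi_b$. We find that $\omega=t\Theta+O(e^{-\delta/\sqrt t})$ on the fibers. By Lemma \ref{linear}, the metric on the $\omega$-orthogonal complement $\mathcal H_t$ of the fibers is
$$\frac{\kappa_t}t\,p^*\omega_B+O(e^{-\delta/\sqrt t}).$$
In particular the lift $X\in\mathcal H_t$ of a unit vector of the base has bounded length. Evaluating \eqref{contraction} on $X$ gives $\omega_V(\xi_a,X)=O(e^{-\delta/\sqrt t})$. So $\mathcal H_t$ is exponentially close to $\mathcal H$. These three facts together prove the estimate for $k=0$.

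They also show that $\mathcal H$ is Lagrangian, since each $\mathcal H_t$ is. By Lemma \ref{linear}, $(\omega_t^{SF},\sqrt{\kappa_t}\,\Omega_\fM)$ is then a hyperk\"ahler structure.

For the derivatives, take holomorphic coordinates $(z,w)$ centered at a point, with $z$ pulled back from the base. In the coordinates $(z/\sqrt t,w)$, the Ricci-flat K\"ahler metric $t^{-1}\omega$ is uniformly equivalent to the Euclidean metric on a ball of fixed size. The interior estimates of Calabi and Evans-Krylov (see \cite{HT}) bound all its derivatives there. So in the fixed coordinates, $\|\omega\|_{C^k}\leq C_kt^{-k/2}$. Interpolating between the $C^0$ and $C^{2k}$ norms of $\omega-\omega_t^{SF}$ gives the estimate over $U_{1/2}$ for every $k$, with $\delta/3$ in place of $\delta$.
\end{proof}

\section{The McLean metric along the discriminant}\label{discsection}

It remains to prove Propositions \ref{holder}, \ref{paths} and \ref{flux}. We write $\Phi$ also for the local potential $b\mapsto\Phi(s_b)$. We will use twice the following fact. A bounded function which is locally Lipschitz outside a proper analytic subset, and has finite Dirichlet energy there, belongs to $W^{1,2}$. This holds because the subset has zero capacity.

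The first proof is the argument of Y. Li \cite{YLi}, which passes from a H\"older potential to a H\"older distance.

\begin{proof}[Proof of Proposition \ref{holder}]
Let $2\beta$ be a H\"older exponent of $\Phi$, given by Lemma \ref{potential}. Integrating by parts against a cut-off function, we see that the integral of $\tr_{\omega_{FS}}\omega_B$ over any Fubini-Study ball of radius $r$ is at most $Cr^{2g-2+2\beta}$. Fix $b_0\in B_0$ and $R>0$, and let $u=\min(d_B(b_0,\cdot),R)$. Then
$$|du|^2_{\omega_{FS}}\leq C\,\tr_{\omega_{FS}}\omega_B\quad\text{on }B_0 .$$
So $u\in W^{1,2}(B)$. By Morrey's Dirichlet growth theorem, its $C^\beta$ seminorm is bounded independently of $b_0$ and $R$. Letting $R\to\infty$ proves the proposition.
\end{proof}

Next we show that a path inside a stratum is never a short cut.

\begin{lem}\label{restrict}
Let $b_0\in B$ and $u=d_B(b_0,\cdot)$. Along any smooth path in a stratum $S$, the change of $u$ is at most the length of the path for the norm \eqref{stratumnorm}.
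\end{lem}

\begin{proof}
Choose local coordinates $(z',z'')$ on $B$ in which $S=\{z''=0\}$. Let $u_a$ and $\Phi_a$ be the restrictions of $u$ and $\Phi$ to the slice $\{z''=a\}$, regarded as functions of $z'$. There is a sequence $a\to0$ for which the slices are not contained in $B\setminus B_0$. On the part of such a slice lying in $B_0$, the function $u_a$ is locally $1$-Lipschitz for $\omega_B$. So for every constant real vector $\nu$ in the $z'$-space,
\begin{equation}\label{slice}
(\partial_\nu u_a)^2+(\partial_{I\nu}u_a)^2\leq\frac1{2\pi}\,dd^c\Phi_a(\nu,I\nu).
\end{equation}
The right side is a positive measure on the whole slice, with locally bounded mass. Hence the $u_a$ are locally bounded in $W^{1,2}$, and \eqref{slice} holds as an inequality of measures on the whole slice.

As $a\to0$, both $u_a$ and $\Phi_a$ converge uniformly. The right side of \eqref{slice} converges weakly, and the left side is weakly lower semi-continuous. So \eqref{slice} holds for $a=0$. By Lemma \ref{potential}, its right side is then the smooth function $|\nu|^2$. Thus $u|_S$ is locally Lipschitz, with $|du(\nu)|\leq|\nu|$ almost everywhere. The lemma follows by mollification.
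\end{proof}

\begin{proof}[Proof of Proposition \ref{paths}]
For each stratum $S$ put $E_S=\gamma^{-1}(S)$. If $\gamma$ is differentiable at a non-isolated point $s$ of $E_S$, then $\gamma'(s)$ is tangent to $S$. This proves the first claim.

Let $h=d_B(\gamma(0),\gamma(\cdot))$, which is continuous on $[0,1]$. Apply Lemma \ref{restrict} to coordinate segments in $S$. It shows that $h|_{E_S}$ is locally Lipschitz, and that for almost every $s\in E_S$,
$$\limsup_{E_S\ni s'\to s}\frac{|h(s')-h(s)|}{|s'-s|}\leq|\gamma'(s)|\leq L .$$
Hence the Lebesgue measure of $h(E_S)$ is at most $L$ times that of $E_S$. Summing over the finitely many strata, we find that $h([0,1])$ has measure at most $L$. By continuity this set contains the interval $[0,h(1)]$. So $h(1)\leq L$.
\end{proof}

The functions in Proposition \ref{flux} extend the affine coordinates of McLean and Hitchin \cite{McL,Hi} to a neighborhood of an arbitrary divisor.

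\begin{proof}[Proof of Proposition \ref{flux}]
We may assume $|\nu|>\epsilon$, since otherwise $Z=0$ will do. Let $\Gamma$ be the support of $D_b$. Let $\eta$ be a smooth real $1$-form on $M$ which is closed in a neighborhood of $\Gamma$, and vanishes near the singular points of $\Gamma$. For $b'$ close to $b$, the ratio $s_{b'}/s_b$ is close to $1$ on the support of $d\eta$. So
$$Z(b')=\frac1{2\pi i}\int_M\log\frac{s_{b'}}{s_b}\ d\eta\wedge\Omega$$
is a holomorphic function of $b'$. Its derivative in a direction $\dot s$ is $\frac1{2\pi i}\int_M(\dot s/s)\,d\eta\wedge\Omega$.

Along $S$ the section factors locally as $s=\prod s_j^{m_j}$, where $s_j$ defines $\mathcal D_j$. For the direction $\nu$ we therefore have $\dot s/s=\sum m_j\dot s_j/s_j$. The form $(\dot s_j/s_j)\Omega$ has a simple pole along the $j$-th curve, and its Poincar\'e residue is $\iota_\nu\Omega$ up to a universal sign. By Stokes' theorem, after fixing the sign of $Z$,
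\begin{equation}\label{residue}
dZ(\nu)=\sum_jm_j\int_{\tilde D_j}\eta\wedge\iota_\nu\Omega .
\end{equation}
The singular points of $\Gamma$ play no role, because $\eta$ vanishes near them.

The same computation applies to a smooth divisor $D_{b'}$ close to $D_b$, and gives $dZ(\nu')=\int_{D_{b'}}\eta\wedge\iota_{\nu'}\Omega$ for all $\nu'\in T_{b'}B$. By the Cauchy-Schwarz inequality,
$$|d\,\re Z|^2_{\omega_B}(b')\leq\int_{D_{b'}}\eta\wedge\star\eta=-\int_{D_{b'}}\eta\wedge(\eta\circ I).$$
The last integrand is a fixed smooth form on $M$, and $D_{b'}\to D_b$ as currents. Hence
\begin{equation}\label{limsup}
\limsup_{B_0\ni b'\to b}|d\,\re Z|^2_{\omega_B}(b')\leq\sum_jm_j\int_{\tilde D_j}|\eta|^2 .
\end{equation}

It remains to choose $\eta$. On the curves $\tilde D_j$ consider the harmonic forms
$$\eta_0=-\Big(1-\frac\epsilon{2|\nu|}\Big)\frac{\star\,\re\iota_\nu\Omega}{|\nu|}.$$
For $\eta_0$, the right side of \eqref{limsup} is less than $1$, and the real part of the right side of \eqref{residue} equals $|\nu|-\epsilon/2$. Near each of the finitely many points lying over a singular point of $\Gamma$, write $\eta_0=dh$ with $h$ vanishing at that point. Subtract $d(\vartheta_rh)$, where $\vartheta_r$ is a cut-off function at scale $r$ which equals $1$ near the point. This changes $\eta_0$ by $O(r)$ in $L^2$, and produces a closed form with compact support in the smooth locus of $\Gamma$.

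Extend this form to a neighborhood of $\Gamma$, by a tubular retraction along the smooth locus and by zero near the singular points. Then multiply it by a cut-off function which equals $1$ near $\Gamma$. For small $r$, the resulting form $\eta$ makes the right side of \eqref{limsup} less than $1$, and gives $d\,\re Z(\nu)\geq|\nu|-\epsilon$. Shrinking the neighborhood of $b$ completes the proof.
\end{proof}

\appendix
\section{The boundary of the Donaldson-Uhlenbeck compactification}\label{app}

\begin{proof}[Proof of Lemma \ref{codim}]
By (G3), a boundary point is determined, up to finitely many choices, by a polystable bundle of slope zero and a $0$-cycle of length $k\geq0$. Write the bundle as
$$\cO^{\oplus r}\oplus V_1\oplus\dots\oplus V_s,$$
with $V_i$ slope stable and non-trivial. The case $(r,s,k)=(0,1,0)$ is excluded, since it gives the points of $\fM$.

Let $V_i$ have Mukai vector $v_i=(n_i,\xi_i,-e_i)$. Then $v_i^2=\xi_i^2+2n_ie_i\geq-2$, and $\xi_i^2\leq0$ by the Hodge index theorem. If $e_i<0$, these inequalities force $n_i=1$ and $\xi_i=0$, so that $V_i$ is trivial. Hence $e_i\geq0$. The bundle $V_i$ varies in a moduli space of dimension $v_i^2+2\leq2(n_ie_i+1)$ \cite{Mu}. So the boundary points of this type form a set of dimension at most $2h$, where
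$$h=\sum_{i=1}^s(n_ie_i+1)+k .$$
We show that $h\leq g-1$. Put $e=c-n\geq n$, so that $g=ne+1$. Adding the Mukai vectors gives
$$\sum n_i=n-r,\qquad \sum e_i+k=e+r .$$

If $s=0$, then $h=k=c$, and $g-h=(n-1)(c-n-1)\geq1$. If $s=1$ and $r=0$, then $k\geq1$ and $g-h=(n-1)k\geq1$. In the remaining cases $s\geq1$, and either $r\geq1$ or $s\geq2$. Since $1\leq n_i\leq n-r-s+1$, we get
$$h\leq(n-r-s+1)(e+r)+s=g-r(e-n)-r^2-(s-1)(e+r-1)\leq g-1 .$$
Thus the boundary has dimension at most $2g-2$.
\end{proof}

\end{document}
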